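\documentclass{amsart}

\usepackage{palatino}
\usepackage{parskip}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cnj}[thm]{Conjecture}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\OP}{\operatorname}
\newcommand{\vol}{\OP{vol}}
\newcommand{\hvol}{\OP{vol}_{\mathrm{Ham}}}
\newcommand{\tr}{\OP{tr}}
\newcommand{\cp}[1]{\CC\PP^{#1}}
\newcommand{\rp}[1]{\RR\PP^{#1}}

\title{Hamiltonian volume of the real forms of a quadric}
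\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Hamiltonian deformations of the homogeneous Lagrangians
$(S^p\times S^q)/\pm1$ in the complex quadric and show that each of them, for
$1\leq p\leq q$, degenerates into a union of two others. For $q\geq3$ we deduce
that the volume can be decreased. The cases $p=q\geq3$ disprove Oh's conjecture
that an Einstein real form with positive Ricci curvature minimises volume in
its Hamiltonian isotopy class. For fixed $p$ and large $q$ we prove that the
infimal volume is asymptotic to that of $p+1$ spheres, a multiplicity which is
detected by Floer cohomology in characteristic 2.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hamiltonian volume}

Floer theory forces Lagrangian submanifolds to intersect, and integral geometry
converts intersections into volume. A Lagrangian can therefore have least volume
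among its Hamiltonian deformations even when it is unstable as a minimal
submanifold.

\begin{dfn}
The {\em Hamiltonian volume} of a closed Lagrangian submanifold $L$ of a
K\"ahler manifold $X$ is
\[\hvol(L)=\inf\{\vol(\psi(L))\ :\ \psi\in\OP{Ham}(X)\}.\]
We call $L$ {\em Hamiltonian volume minimising} if $\hvol(L)=\vol(L)$. We call
$L$ a {\em real form} if it is the fixed locus of an antiholomorphic isometric
involution of $X$.
\end{dfn}

Kleiner and Oh proved that the real form $\rp{n}\subset\cp{n}$ is Hamiltonian
volume minimising \cite{Oh90}. This led Oh to the following conjecture
\cite{Oh90,Oh93}; see also the accounts in \cite{IOS,IST}.

\begin{cnj}[Oh]\label{cnj:oh}
Let $L$ be a compact real form of a K\"ahler--Einstein manifold. If the induced
metric on $L$ is Einstein with positive Ricci curvature then $L$ is Hamiltonian
volume minimising.
\end{cnj}

We will give counterexamples. A heuristic is suggested by the work of Evans and Lekili
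\cite{EL} on homogeneous Lagrangians. By computing ranks of Floer cohomology
groups, they found that in characteristic 5, with suitable local systems, the
Clifford torus in $\cp{3}$ is a sum of two copies of another homogeneous
Lagrangian. Suppose that a decomposition of this kind can be approached by a
Hamiltonian isotopy. Then the pieces compete with the original Lagrangian for
least volume, and they may win.

In Part 1 we use symmetry to construct such isotopies in the quadric. In Part 2
we compare volumes, and we use Floer cohomology to show that in a range of cases
the count of pieces determines the Hamiltonian volume.

\subsection{The real forms of the quadric}

The quadric $Q^n\subset\cp{n+1}$ is K\"ahler--Einstein. For $p+q=n$ it has a
real form
\[L_{p,q}\cong(S^p\times S^q)/\pm1,\]
which is an orbit of $SO(p+1)\times SO(q+1)$. We scale the metric so that both
spheres have radius one. In particular $L_{0,n}$ is the unit sphere $S^n$.

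Iriyeh, Ono and Sakai \cite{IOS} proved that $L_{1,1}$ is Hamiltonian volume
minimising, and Iriyeh, Sakai and Tasaki \cite{IST} proved the same for
$L_{0,n}$. For $1\leq p\leq q$, the second variation of volume along Hamiltonian
flows is nonnegative exactly when $q-p\leq2$; see \cite{MO}. This leaves three
infinite families of Hamiltonian stable real forms. We decide all but two of
their members.

\begin{mainthm}\label{main}
Let $1\leq p\leq q$ and $n=p+q$.
\begin{enumerate}
\item[(a)] (Proposition \ref{prp:split}) If $k,l\geq0$ and $k+l=p-1$ then
\[\hvol(L_{p,q})\leq\vol(L_{k,n-k})+\vol(L_{l,n-l}).\]
\item[(b)] (Corollary \ref{cor:notmin}) If $q\geq3$ then $L_{p,q}$ is not
Hamiltonian volume minimising.
\item[(c)] (Lemma \ref{lma:exp}) For $p=q$ the failure is exponential:
\[\limsup_{p\to\infty}\left(\frac{\hvol(L_{p,p})}{\vol(L_{p,p})}\right)^{1/p}
\leq\left(\frac{16}{27}\right)^{1/4}.\]
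\item[(d)] (Theorem \ref{thm:limit}) For each fixed $p$,
\[\lim_{q\to\infty}\frac{\hvol(L_{p,q})}{\vol(S^{n})}=p+1.\]
\item[(e)] (Theorem \ref{thm:exact}) For all sufficiently large $n$,
$\hvol(L_{1,n-1})=2\vol(S^n)$.
\end{enumerate}
\end{mainthm}

The metric on $L_{p,p}$ is Einstein with constant $p-1$, so part (b) has the
following consequence.

\begin{maincor}
Conjecture \ref{cnj:oh} is false. It fails for $L_{p,p}\subset Q^{2p}$ whenever
$p\geq3$.
\end{maincor}

\begin{rmk}
The multiplicity $p+1$ is a ratio of Floer ranks. Over $\ZZ/2$ the groups
$HF(L_{p,q},L_{p,q})$ and $HF(S^n,L_{p,q})$ have ranks $2(p+1)$ and $2$
\cite{Oh95,IST}. As in \cite{EL}, the characteristic matters: in any other
characteristic the cohomology of $L_{p,q}$ has rank at most four. The
multiplicity is additive under the degeneration in (a), since
$(k+1)+(l+1)=p+1$. The counterexamples arise because volume is not. Floer theory
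is needed for the lower bounds in (d) and (e), but not for (a)--(c).
\end{rmk}

\begin{rmk}
Many product tori and toric fibres are Hamiltonian stable without being
Hamiltonian volume minimising \cite{Vit,IO}. Those tori are not minimal
submanifolds, so they lie outside Conjecture \ref{cnj:oh}. We know of no earlier
counterexample to it.
\end{rmk}

\begin{rmk}
We do not decide the cases $L_{1,2}\subset Q^3$ and $L_{2,2}\subset Q^4$. Our
results also say nothing about Oh's separate conjecture that the Clifford torus
in $\cp{n}$ is Hamiltonian volume minimising.
\end{rmk}

\part{Splitting a homogeneous Lagrangian}

\section{Geometry of the quadric}

\subsection{K\"ahler form and metric}\label{sct:metric}

Let $Q^n=\{[z]\in\cp{n+1}:\sum z_j^2=0\}$ and let $\mathcal{S}$ be the manifold
of orthonormal pairs $(a,b)$ in $\RR^{n+2}$. The map
\[\pi\colon\mathcal{S}\to Q^n,\qquad\pi(a,b)=[a+ib]\]
is a circle bundle whose fibres are tangent to $(-b,a)$. It identifies $Q^n$
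with the space of oriented 2-planes in $\RR^{n+2}$. Put
$\alpha=\langle b,da\rangle$. The metric and K\"ahler form are given by
\begin{equation}\label{eq:metric}
\pi^*g=|da|^2+|db|^2-2\alpha^2,\qquad\pi^*\omega=-d\alpha.
\end{equation}
This is a multiple of the restricted Fubini--Study metric, and it satisfies
$\OP{Ric}=ng$.

The group $G=SO(n+2)$ acts transitively on $Q^n$ by Hamiltonian isometries. The
tangent space at $[a+ib]$ is $\{a,b\}^\perp\otimes\CC\cong\CC^n$. The stabiliser
is $SO(2)\times SO(n)$; its first factor acts on $\CC^n$ by unit scalars and its
second by real matrices.

\subsection{Real forms}

Let $V\subset\RR^{n+2}$ be a subspace of dimension $p+1$ whose orthogonal
complement $W$ has dimension $q+1$. Write $S(V)$ and $S(W)$ for their unit
spheres. Let $R$ be the linear map equal to $1$ on $V$ and $-1$ on $W$. Then
$[z]\mapsto[R\bar z]$ is an antiholomorphic isometric involution of $Q^n$. A
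fixed point has a representative with $R\bar z=z$, that is, with $z\in V+iW$.
The fixed locus is therefore
\[L_V=\{[a+iy]\ :\ a\in S(V),\ y\in S(W)\}.\]
This is the real form $L_{p,q}$.

The form $\alpha$ vanishes on $S(V)\times S(W)$. By \eqref{eq:metric}, the
induced metric on $L_V$ is thus the quotient by $\pm1$ of the product of the two
round metrics. Writing $\sigma_j=\vol(S^j)$, with $\sigma_0=2$, we obtain
\begin{equation}\label{eq:vol}
\vol(L_{p,q})=\tfrac12\sigma_p\sigma_q.
\end{equation}

\section{Hamiltonian deformations with symmetry}

Throughout this section $p,q\geq1$. We deform $L_V$ through Lagrangians which
are invariant under $SO(W)$.

\subsection{Graphs}

\begin{dfn}
A smooth function $f\colon S(V)\to\RR$ is {\em admissible} if it is even and
$|\nabla f|<1$ everywhere. For such a function put $w=\sqrt{1-|\nabla f|^2}$ and
define
\[j_f\colon S(V)\times S(W)\to\mathcal{S},\qquad
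j_f(a,y)=\big(a,\ \nabla f(a)+w(a)y\big).\]
Here $\nabla f(a)$ is regarded as a vector in $V$ orthogonal to $a$. We write
$L_f$ for the image of $\pi\circ j_f$.
\end{dfn}

\begin{lma}\label{lma:graph}
If $f$ is admissible then $L_f$ is an embedded Lagrangian, double covered by
$\pi\circ j_f$, and $L_f=\psi(L_V)$ for some $\psi\in\OP{Ham}(Q^n)$.
\end{lma}
\begin{proof}
Since $\nabla f$ is odd and $w$ is even, $j_f(-a,-y)=-j_f(a,y)$. Hence
$\pi\circ j_f$ descends to a map $L_V\to Q^n$.

Write $j_f(a,y)=(a,b)$. As $w>0$ we have $b\notin V$, so the plane spanned by
$a$ and $b$ meets $V$ exactly in $\RR a$. The oriented plane therefore
determines $(a,b)$, and hence $(a,y)$, up to a common sign. So the descended map
is injective.

Suppose that $d(\pi\circ j_f)$ kills a tangent vector $(\dot a,\dot y)$. Then
$(\dot a,\dot b)$ is a multiple of $(-b,a)$. Since $\dot a\in V$ and
$b\notin V$, the multiple is zero. So $\dot a=0$, and then $0=\dot b=w\dot y$.
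The descended map is thus an embedding.

Now consider the family $J(t,a,y)=j_{tf}(a,y)$ for $t\in[0,1]$. Its first
component does not depend on $t$, so $J^*\alpha=t\,df$ and
\[J^*\pi^*\omega=-dt\wedge df.\]
Each $L_{tf}$ is therefore Lagrangian. The isotopy is exact, because the even
function $f$ descends to $L_V$. An exact isotopy of closed embedded Lagrangians
is induced by an ambient Hamiltonian isotopy \cite[Section 6.1]{Pol}.
\end{proof}

\begin{lma}\label{lma:graphvol}
Let $f$ be admissible, with Hessian $H$. Define a metric on $S(V)$ by
\[g_f(v,v)=|v|^2-df(v)^2+|Hv|^2+dw(v)^2.\]
Then
\[\vol(L_f)=\tfrac12\sigma_q\int_{S(V)}w^q\,d\!\vol_{g_f}.\]
\end{lma}
\begin{proof}
The derivative of $\nabla f\colon S(V)\to V$ in the direction $v$ is
$Hv-df(v)a$, and $j_f^*\alpha=df$. So \eqref{eq:metric} pulls back to
$g_f+w^2|dy|^2$.
\end{proof}

\subsection{Degeneration into two real forms}

We now let $|\nabla f|$ tend to one, so that the $SO(W)$-orbits collapse away
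from the critical set of $f$. This is a version of the familiar degeneration of
the graph of a differential to a union of conormal bundles. Read backwards, it
is a Lagrangian surgery along a clean intersection; compare \cite{MW}. It will
be useful to allow an arbitrary metric.

\begin{prp}\label{prp:split}
Let $V=V_1\oplus V_2$ be an orthogonal splitting with $\dim V_1=k+1$ and
$\dim V_2=l+1$, where $k,l\geq0$. There are admissible functions $f_\epsilon$
such that, for every Riemannian metric $g'$ on $Q^n$,
\[\limsup_{\epsilon\to0}\vol_{g'}(L_{f_\epsilon})\leq
\vol_{g'}(L_{V_1})+\vol_{g'}(L_{V_2}).\]
In particular $\hvol(L_{p,q})\leq\vol(L_{k,n-k})+\vol(L_{l,n-l})$.
\end{prp}
\begin{proof}
Write the points of $S(V)$ as $a_1\cos t+a_2\sin t$, with $a_i\in S(V_i)$ and
$t\in[0,\pi/2]$. Choose a smooth function $\vartheta_\epsilon$ on $[0,\pi/2]$
which
\begin{itemize}
\item vanishes near both endpoints,
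\item is monotone on $[0,\epsilon]$ and on $[\pi/2-\epsilon,\pi/2]$,
\item equals $\pi/2-\epsilon$ on $[\epsilon,\pi/2-\epsilon]$.
\end{itemize}
Let $f_\epsilon$ be a function of $t$ with derivative
$\sin\vartheta_\epsilon(t)$. It is constant near $S(V_1)$ and near $S(V_2)$, so
it is smooth on $S(V)$, and it is admissible.

Put $M=S(V_1)\times S(V_2)\times S(W)$, a manifold of dimension $n-1$. Define
$\Phi\colon[0,\pi/2]^2\times M\to Q^n$ by
\begin{multline*}
\Phi(t,\vartheta,a_1,a_2,y)=\\
\big[a_1\cos t+a_2\sin t
+i\big((a_2\cos t-a_1\sin t)\sin\vartheta+y\cos\vartheta\big)\big].
\end{multline*}
Up to sets of measure zero, the restriction of $\Phi$ to
$\{\vartheta=\vartheta_\epsilon(t)\}$ covers $L_{f_\epsilon}$ twice. On two of
the sides of the square we have
\begin{align*}
\Phi|_{t=0}&=[a_1+i(a_2\sin\vartheta+y\cos\vartheta)],\\
\Phi|_{t=\pi/2}&=[a_2+i(-a_1\sin\vartheta+y\cos\vartheta)].
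\end{align*}
Up to sets of measure zero, these maps cover $L_{V_1}$ and $L_{V_2}$ twice. On
the side $\vartheta=\pi/2$ the map $\Phi$ does not depend on $y$.

For a vector $v$ tangent to the square at $(t,\vartheta)$, let
\[N_{t,\vartheta}(v)=\frac12\int_M
\big|\Phi_*v\wedge\Phi_*e_1\wedge\cdots\wedge\Phi_*e_{n-1}\big|_{g'},\]
where $e_1,\ldots,e_{n-1}$ is a local orthonormal frame of $M$. This is a
seminorm in $v$, and it depends continuously on $(t,\vartheta)$. Hence
\[\vol_{g'}(L_{f_\epsilon})\leq
\int_0^{\pi/2}N_{t,\vartheta_\epsilon(t)}(\partial_t)\,dt+
\int_0^{\pi/2}N_{t,\vartheta_\epsilon(t)}(\partial_\vartheta)\,
|\vartheta_\epsilon'(t)|\,dt.\]
Since $q\geq1$ we have $N_{t,\pi/2}(\partial_t)=0$. So the first integral tends
to zero by bounded convergence.

The second integrand is supported within $\epsilon$ of the endpoints, where
$\vartheta_\epsilon$ runs monotonically between $0$ and $\pi/2-\epsilon$. By
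uniform continuity of $N$, the second integral tends to
\[\int_0^{\pi/2}N_{0,\vartheta}(\partial_\vartheta)\,d\vartheta+
\int_0^{\pi/2}N_{\pi/2,\vartheta}(\partial_\vartheta)\,d\vartheta
=\vol_{g'}(L_{V_1})+\vol_{g'}(L_{V_2}).\]
The last assertion follows from Lemma \ref{lma:graph}.
\end{proof}

\part{Applications to Hamiltonian volume}

\section{Real forms which do not minimise volume}

\subsection{Comparing volumes}

\begin{exm}
In $Q^8$, Equation \eqref{eq:vol} gives
\[\vol(L_{4,4})=\frac{32\pi^4}{9},\qquad\vol(L_{1,7})=\frac{\pi^5}{3},\qquad
\vol(L_{2,6})=\frac{32\pi^4}{15}.\]
Proposition \ref{prp:split} with $(k,l)=(1,2)$ then shows that
\[\frac{\hvol(L_{4,4})}{\vol(L_{4,4})}\leq\frac{3\pi}{32}+\frac35<0.9.\]
This already disproves Conjecture \ref{cnj:oh}.
\end{exm}

For the general case put $h_j=\int_0^\pi\sin^jt\,dt$. This sequence is strictly
decreasing, with $h_2=\pi/2$, $h_3=4/3$ and $h_j\sim\sqrt{2\pi/j}$. We use the
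standard identities
\begin{equation}\label{eq:spheres}
\sigma_{j+1}=h_j\sigma_j,\qquad\sigma_{j+2}=\frac{2\pi}{j+1}\sigma_j,\qquad
\sigma_{2j+1}=2^{-j-1}h_j\sigma_j^2.
\end{equation}
The last of these comes from writing $S^{2j+1}$ as the join of two copies of
$S^j$.

\begin{lma}\label{lma:compare}
Let $1\leq p\leq q$ and $q\geq3$. Take $(k,l)=(0,0)$ if $p=1$ and
$(k,l)=(1,p-2)$ otherwise. Then
\[r(p,q):=\frac{\vol(L_{k,n-k})+\vol(L_{l,n-l})}{\vol(L_{p,q})}\leq1,\]
with equality exactly when $p=q=3$.
\end{lma}
\begin{proof}
For $j<p$ we have
\[\frac{\vol(L_{j,n-j})}{\vol(L_{p,q})}
=\frac{\sigma_j}{\sigma_p}\,h_qh_{q+1}\cdots h_{q+p-j-1}.\]
So $r(p,q)$ is strictly decreasing in $q$, and we need only treat
$q=\max(p,3)$. The formula gives $r(1,3)=8/(3\pi)$ and
$r(2,3)=\frac23+\frac14$, both of which are less than one.

For $p\geq3$, Equation \eqref{eq:spheres} gives
\[\frac{\sigma_{p-2}\sigma_{p+2}}{\sigma_p^2}=\frac{p-1}{p+1},\qquad
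\frac{\sigma_1\sigma_{2p-1}}{\sigma_p^2}
=\frac{2p\,\sigma_{2p+1}}{\sigma_p^2}=\frac{p\,h_p}{2^p}.\]
Therefore
\[r(p,p)=1-\frac{2(1-b_p)}{p+1},\qquad\text{where}\quad
b_p=\frac{p(p+1)h_p}{2^{p+1}}.\]
Finally $b_3=1$ and $b_{p+1}/b_p<(p+2)/(2p)<1$.
\end{proof}

\begin{lma}\label{lma:exp}
We have $\hvol(L_{p,p})\leq(16/27)^{p/4}e^{O(\log p)}\vol(L_{p,p})$ as
$p\to\infty$.
\end{lma}
\begin{proof}
Apply Proposition \ref{prp:split} with $|k-l|\leq1$. Stirling's formula gives
$\sigma_j=(2\pi e/j)^{j/2}e^{O(\log j)}$. So for $j=p/2+O(1)$,
\[\frac{\sigma_j\sigma_{2p-j}}{\sigma_p^2}
=\left(\frac12\right)^{-p/4}\left(\frac32\right)^{-3p/4}e^{O(\log p)}.\qedhere\]
\end{proof}

\subsection{The borderline case}

When $p=q=3$ the two pieces have the same total volume as $L_{3,3}$. They are
unstable, however, and we can shrink one without moving the other.

\begin{thm}[Oh \cite{Oh90}]\label{thm:second}
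Let $L$ be a closed minimal Lagrangian in a K\"ahler manifold with
$\OP{Ric}=\kappa g$. Let $\psi_t$ be the Hamiltonian flow of a function whose
restriction to $L$ is $u$. Then
\[\frac{d^2}{dt^2}\Big|_{t=0}\vol(\psi_t(L))
=\int_L\big((\Delta u)^2-\kappa|\nabla u|^2\big).\]
\end{thm}

Real forms are totally geodesic, so the theorem applies to them.

\begin{lma}\label{lma:33}
The real form $L_{3,3}\subset Q^6$ is not Hamiltonian volume minimising.
\end{lma}
\begin{proof}
Split $V$ into two planes $V_1$ and $V_2$. Both $L_{V_1}$ and $L_{V_2}$ are
copies of $(S^1\times S^5)/\pm1$, and their volumes add up to $\vol(L_{3,3})$ by
Lemma \ref{lma:compare}. An oriented plane which belongs to both contains a unit
vector from each $V_i$. So
\[Z=L_{V_1}\cap L_{V_2}=\{[a_1+ia_2]\ :\ a_i\in S(V_i)\},\]
which is a submanifold of codimension four in $L_{V_1}$.

Let $\theta$ be the angle on $S^1$. The function $u=\cos2\theta$ descends to
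$L_{V_1}$ and is a Laplace eigenfunction with eigenvalue $4$. Since $\kappa=6$,
the quadratic form in Theorem \ref{thm:second} takes the negative value
$-8\int u^2$ on it.

Let $d$ be the distance to $Z$ in $L_{V_1}$. Choose a smooth function $\chi$ on
$\RR$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
$\chi_\delta=\chi(\log d/\log\delta)$ for small $\delta>0$. This function
vanishes near $Z$ and equals one where $d\geq\delta$. Its derivatives are
supported in $\{\delta^2\leq d\leq\delta\}$, where
\[|\nabla\chi_\delta|+|\nabla^2\chi_\delta|
=O\big(d^{-2}|\log\delta|^{-1}\big).\]
As $Z$ has codimension four, the square of this bound has integral
\[O\left(|\log\delta|^{-2}\int_{\delta^2}^{\delta}x^{-4}x^3\,dx\right)
=O\big(|\log\delta|^{-1}\big).\]
Hence $\chi_\delta u\to u$ in $W^{2,2}$, and the quadratic form is negative on
$\chi_\delta u$ for some $\delta$.

The support of $\chi_\delta u$ is disjoint from $L_{V_2}$, so $\chi_\delta u$
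extends to a Hamiltonian on $Q^6$ which vanishes near $L_{V_2}$. For small
$t\neq0$ its flow $\psi_t$ fixes $L_{V_2}$ and strictly decreases the volume of
$L_{V_1}$. Proposition \ref{prp:split} with $g'=\psi_t^*g$ now gives
\[\limsup_{\epsilon\to0}\vol(\psi_t(L_{f_\epsilon}))
\leq\vol(\psi_t(L_{V_1}))+\vol(L_{V_2})<\vol(L_{3,3}).\qedhere\]
\end{proof}

Proposition \ref{prp:split} and Lemmas \ref{lma:compare} and \ref{lma:33}
together prove:

\begin{cor}\label{cor:notmin}
If $1\leq p\leq q$ and $q\geq3$ then $\hvol(L_{p,q})<\vol(L_{p,q})$.
\end{cor}

\section{Floer cohomology and integral geometry}

We turn to lower bounds. From now on $1\leq p\leq q$, $n\geq3$ and $L=L_{p,q}$.
We combine Floer theory with integral geometry in the manner of Kleiner and Oh
\cite{Oh90}. In \cite{IST}, using an estimate of L\^e \cite{Le}, the
deformations of $L$ are intersected with translates of the sphere, and this
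gives $\hvol(L)\geq\sigma_n$. To detect the multiplicity $p+1$ we intersect with
translates of $L$ instead.

\subsection{Counting intersections}

\begin{thm}[Oh \cite{Oh95}; see also \cite{IST}]\label{thm:floer}
Let $L$ be a real form of an irreducible Hermitian symmetric space of compact
type. Then $HF(L,L;\ZZ/2)\cong H^*(L;\ZZ/2)$. In particular, a Hamiltonian image
of $L$ which is transverse to $L$ meets it in at least $\dim H^*(L;\ZZ/2)$
points.
\end{thm}

\begin{lma}\label{lma:count}
Let $\psi\in\OP{Ham}(Q^n)$. For almost every $\gamma\in G$,
\[\#(\psi(L)\cap\gamma L)\geq2(p+1),\qquad\#(L_{0,n}\cap\gamma L)=2.\]
\end{lma}
\begin{proof}
The manifold $L$ is the sphere bundle of a vector bundle of rank $q+1$ over
$\rp{p}$. Its mod 2 Euler class vanishes since $q+1>p$, so
$\dim H^*(L;\ZZ/2)=2(p+1)$. By Sard's theorem $\gamma^{-1}\psi(L)$ is transverse
to $L$ for almost every $\gamma$. The first claim now follows from Theorem
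\ref{thm:floer}.

The sphere $L_{0,n}$ consists of the oriented planes containing a fixed vector
$e$. For almost every $\gamma$, the components of $e$ in $\gamma V$ and
$\gamma W$ are both nonzero. A plane of $\gamma L$ which contains $e$ must be
the span of these components, and both orientations occur.
\end{proof}

\subsection{The Poincar\'e formula}

For real $n$-planes $P,P'\subset\CC^n$, let $|P\wedge P'|$ denote the absolute
value of the determinant of the orthogonal projection $P\to(P')^\perp$.

\begin{thm}[Howard \cite{Howard}]\label{thm:poincare}
There is a constant $\beta_n>0$ such that, for compact $n$-dimensional
submanifolds $K,K'\subset Q^n$,
\[\int_G\#(K\cap\gamma K')\,d\gamma=\beta_n\int_{K\times K'}A(x,x')\,dx\,dx'.\]
Here $d\gamma$ is the Haar probability measure, and $A(x,x')$ is the mean of
$|T_xK\wedge\gamma_*T_{x'}K'|$ over those $\gamma\in G$ with $\gamma x'=x$.
\end{thm}

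We make this explicit when $K'=L$ and $K$ is Lagrangian. By Section
\ref{sct:metric}, the $G$-translates of tangent planes of $L$ in
$T_xQ^n\cong\CC^n$ are the planes $e^{i\phi}(E\oplus iE^\perp)$, where $E$ is a
$p$-plane in $\RR^n$. Every unitary matrix is a product $O_1\Theta O_2$ with
$O_1,O_2$ real orthogonal and $\Theta$ diagonal. So every Lagrangian plane is
$SO(n)$-equivalent to
\[P_\theta=e^{i\theta_1}\RR\oplus\cdots\oplus e^{i\theta_n}\RR\]
for some $\theta\in(\RR/\pi\ZZ)^n$.

Put $s_j=\sin(\theta_j-\phi)$ and $c_j=\cos(\theta_j-\phi)$, and let $S$ and $C$
be the diagonal matrices with these entries. Write $\Pi_E$ for orthogonal
projection onto $E$. Then
\[D:=|P_\theta\wedge e^{i\phi}(E\oplus iE^\perp)|
=|\det(\Pi_ES+\Pi_{E^\perp}C)|.\]
With $\EE$ denoting the mean over a uniformly distributed $E$, define
\[F(\theta)=\int_{-\pi/2}^{\pi/2}\EE D\,d\phi.\]
Adding a constant to all the $\theta_j$ does not change $F$. For the tangent
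planes of the sphere $L_{0,n}$ all the $\theta_j$ are equal, and $F$ takes the
value
\[F(0)=\int_{-\pi/2}^{\pi/2}|\sin\phi|^p\cos^q\phi\,d\phi.\]

\begin{cor}\label{cor:lower}
We have $\hvol(L)\geq(p+1)\sigma_n\,F(0)/\max F$.
\end{cor}
\begin{proof}
Since $L$ is homogeneous, Theorem \ref{thm:poincare} reads
$\int_G\#(K\cap\gamma L)\,d\gamma=\beta\int_KF$ for Lagrangian $K$, with $\beta$
independent of $K$. Take $K=L_{0,n}$ and then $K=\psi(L)$. By Lemma
\ref{lma:count},
\[2=\beta\sigma_nF(0),\qquad2(p+1)\leq\beta\vol(\psi(L))\max F.\qedhere\]
\end{proof}

\subsection{Estimating the mean angle}

\begin{lma}\label{lma:angle}
For fixed $p$, we have $\max F/F(0)\to1$ as $n\to\infty$.
\end{lma}
\begin{proof}
Substitute $\phi=\tau/\sqrt n$. By dominated convergence,
\[n^{(p+1)/2}F(0)\longrightarrow\int_\RR|\tau|^pe^{-\tau^2/2}\,d\tau.\]
For each $n$ choose $\theta$ maximising $F$. We will bound $n^{p/2}\EE D$ by a
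fixed integrable function of $\tau$, and show that for each $\tau$
\begin{equation}\label{eq:pointwise}
\limsup_{n\to\infty}n^{p/2}\,\EE D\leq|\tau|^pe^{-\tau^2/2}.
\end{equation}
The result then follows from Fatou's lemma.

Add a constant to $\theta$ so that $\sum e^{2i\theta_j}=n\rho$ with
$\rho\in[0,1]$. Put $\lambda=\sum s_j^2$. Then
\begin{align}
\lambda&=n\left(\tfrac12(1-\rho)+\rho\sin^2\phi\right)
\geq n\min\left(\tfrac12,\sin^2\phi\right),\label{eq:lambda}\\
\Big|\sum s_jc_j\Big|&=\tfrac12n\rho\,|\sin2\phi|\leq\sqrt n\,|\tau|.
\label{eq:sc}
\end{align}

\emph{The integrable bound.} Let $J_1$ and $J_2$ be the factors by which $S|_E$
and $C|_{E^\perp}$ scale volume. The transpose of $\Pi_ES+\Pi_{E^\perp}C$ acts
as $S$ on $E$ and as $C$ on $E^\perp$, so $D\leq J_1J_2$.

Each squared Pl\"ucker coordinate of $E$ has mean $\binom{n}{p}^{-1}$. Hence
$\EE J_1^2$ is the mean of $\prod_{j\in I}s_j^2$ over subsets $I$ of size $p$.
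Likewise $\EE J_2^2$ is the mean of $\prod_{j\in I}c_j^2$ over subsets of size
$q$. Maclaurin's inequality and $q\geq n/2$ give
\[\EE J_1^2\leq(\lambda/n)^p,\qquad
\EE J_2^2\leq(1-\lambda/n)^q\leq e^{-\lambda/2}.\]
A proportion $p/n$ of the subsets of size $q$ omit a given index, so we also
have $\EE J_2^2\leq p/n+\min_jc_j^2$. By Cauchy--Schwarz,
\begin{equation}\label{eq:crude}
n^{p/2}\,\EE D\leq\lambda^{p/2}
\min\left(e^{-\lambda/4},\ \big(p/n+\min_jc_j^2\big)^{1/2}\right).
\end{equation}
Equation \eqref{eq:lambda} gives $\lambda\geq2\tau^2/\pi^2$. So the right-hand
side is at most a constant depending on $p$ times $e^{-\tau^2/(4\pi^2)}$.

\emph{The pointwise bound.} Fix $\tau$. The bound \eqref{eq:crude} tends to zero
along any subsequence on which $\lambda\to\infty$. It also does so when
$\lambda$ is bounded and $\min_j|c_j|\leq n^{-1/4}$. In proving
\eqref{eq:pointwise} we may therefore assume that $\lambda$ is bounded and that
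$|c_j|>n^{-1/4}$ for all $j$.

Put $T=SC^{-1}$ and $T_E=\Pi_ET|_E$. Then $D=|\det C|\,|\det T_E|$. We have
$|\det C|\leq e^{-\lambda/2}$, so $\limsup|\det C|\leq e^{-\tau^2/2}$ by
\eqref{eq:lambda}. Since $s_j/c_j=s_jc_j+s_j^3/c_j$, Equation \eqref{eq:sc}
gives
\[|\tr T|\leq\sqrt n\,|\tau|+\lambda n^{1/4}.\]
The traceless part $T_0$ of $T$ has Hilbert--Schmidt norm
$\|T_0\|\leq\|T\|\leq\lambda^{1/2}n^{1/4}$.

For a uniformly distributed unit vector $u$, the random variable
$\langle T_0u,u\rangle$ has $L^p$ norm $O(\|T_0\|/n)$. Indeed, write
$u=\xi/|\xi|$ for a standard Gaussian vector $\xi$. The length $|\xi|$ is
independent of $u$, and $|\xi|^2$ has mean $n$. The sum
$\langle T_0\xi,\xi\rangle=\sum_j(T_0)_{jj}(\xi_j^2-1)$ has $L^p$ norm
$O(\|T_0\|)$ by the Marcinkiewicz--Zygmund inequality.

By polarisation, the same bound holds for each entry of $\Pi_ET_0|_E$ in a
uniformly distributed orthonormal frame of $E$. Thus the $p\times p$ matrix
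$\sqrt n\,T_E$ differs from the scalar $n^{-1/2}\tr T$ by entries of $L^p$ norm
$O(n^{-1/4})$. Expanding the determinant and using H\"older's inequality, we
obtain $\limsup n^{p/2}\,\EE|\det T_E|\leq|\tau|^p$. This proves
\eqref{eq:pointwise}.
\end{proof}

\section{Computing the Hamiltonian volume}

\subsection{The limit for fixed $p$}

A Morse function on $\rp{p}$ which is perfect over $\ZZ/2$ has $p+1$ critical
points. Each of them will contribute the volume of one sphere.

\begin{thm}\label{thm:limit}
For fixed $p\geq1$, we have $\hvol(L_{p,q})/\sigma_{p+q}\to p+1$ as
$q\to\infty$.
\end{thm}
\begin{proof}
The lower bound follows from Corollary \ref{cor:lower} and Lemma
\ref{lma:angle}.

For the upper bound, fix $m>0$. We first construct an admissible Morse function
$f$ on $S^p$ with $2(p+1)$ critical points, at which all eigenvalues of the
Hessian have modulus at least $m$. Start with a small multiple of
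$\sum_jja_j^2$. In a Morse chart it is a constant plus a nondegenerate quadratic
form $B(x)$. Choose a smooth positive function $\eta$ on $[0,\infty)$ which is a
large constant near $0$, equals $1$ outside a compact set, and satisfies
$|r\eta'(r)|\leq\eta(r)$. Replace $B(x)$ by $\eta(|x|/\delta)B(x)$, and do the
same in the antipodal chart.

The new function is the composite of $B$ with the diffeomorphism
$x\mapsto\eta(|x|/\delta)^{1/2}x$, so no critical points are created. The
Hessian at the origin is multiplied by $\eta(0)$, while the gradient changes by
$O(\delta)$. Doing this at each antipodal pair of critical points, with $\delta$
small, gives $f$.

Now let $q\to\infty$ in Lemma \ref{lma:graphvol}. The function $w$ attains its
maximum value $1$ exactly at the critical points of $f$. At such a point $g_f$
has matrix $1+H^2$, and $w(x)=1-\frac12|Hx|^2+O(|x|^3)$ in normal coordinates.
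Laplace's method gives
\[\vol(L_f)\sim\frac{\sigma_q}{2}\left(\frac{2\pi}{q}\right)^{p/2}
\sum_{\OP{Crit}f}\sqrt{\det(1+H^{-2})}.\]
By \eqref{eq:spheres}, $\sigma_{p+q}\sim\sigma_q(2\pi/q)^{p/2}$. Hence
\[\limsup_{q\to\infty}\frac{\hvol(L_{p,q})}{\sigma_{p+q}}
\leq(p+1)(1+m^{-2})^{p/2},\]
and $m$ was arbitrary.
\end{proof}

\subsection{The exact value for $p=1$}

\begin{lma}\label{lma:arcs}
If $n$ is sufficiently large then, for every $\theta\in(\RR/\pi\ZZ)^n$,
\[I_n(\theta):=\frac12\int_{\RR/\pi\ZZ}\sum_{j=1}^n|s_j|\prod_{i\neq j}|c_i|
\,d\phi\leq1.\]
\end{lma}
\begin{proof}
Let $x_1,\ldots,x_n$ be independent and uniform in $[0,1]$. Consider the random
arcs
\[U_j=\{\phi\in\RR/\pi\ZZ\ :\ |\cos(\theta_j-\phi)|\geq x_j\}.\]
Almost surely $U_j$ omits the point $\theta_j+\pi/2$. The integrand above is the
expected density of endpoints of $U_1\cap\cdots\cap U_n$. So $I_n$ is the
expected number of components of this set. Write $I_k$ for the same quantity
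formed from the first $k$ angles.

\emph{Case (a): the angles lie in an arc of length $\pi/3$.} We may assume that
they lie in $[0,\delta]$, where $\delta\leq\pi/3$ and both endpoints occur. The
endpoints of the opposite arc $[\pi/2,\pi/2+\delta]$ are almost surely not in
$\bigcap U_j$. On that arc every $|c_i|$ is at most $\sin\delta$. So the
expected number of components inside it is at most
$\frac12n\delta\sin^{n-1}\delta$.

Each $U_j$ meets the complementary arc in an interval, so that arc contains at
most one component. It contains none if the variables $x_j$ attached to the
angles $0$ and $\delta$ both exceed $\cos(\delta/2)$. Therefore
\begin{align*}
I_n&\leq1-(1-\cos(\delta/2))^2+\tfrac12n\delta\sin^{n-1}\delta\\
&\leq1-\delta^4\left(\tfrac1{100}-\tfrac12n(\sqrt3/2)^{n-4}\right),
\end{align*}
which is at most $1$ for large $n$.

\emph{Case (b): they do not.} We first show that
\begin{equation}\label{eq:increment}
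I_{k+1}\leq I_k+\pi(\sqrt3/2)^k.
\end{equation}
Condition on $U_1,\ldots,U_k$ and take a component of their intersection, of
length $\ell$. If it omits $\theta_{k+1}+\pi/2$ then it meets $U_{k+1}$ in at
most one interval. Otherwise that point cuts it into parts of lengths $\ell_1$
and $\ell_2$. The expected number of intervals is then
\[\sum_{i=1,2}\sin\min(\ell_i,\pi/2)\leq2\sin(\ell/2)
\leq1+\max(\ell-\pi/3,0).\]
The sum of $\max(\ell-\pi/3,0)$ over all components is the measure of the set of
$\phi$ with $[\phi,\phi+\pi/3]\subset U_1\cap\cdots\cap U_k$. This is at most
$\pi$, and it vanishes unless $x_1,\ldots,x_k\leq\sqrt3/2$. This proves
\eqref{eq:increment}.

Next suppose that the first $m$ angles are zero and that the next is
$\delta\in[\pi/6,\pi/2]$. Then
\[I_{m+1}=\frac12\int\Big(m|\sin\phi|\,|\cos\phi|^{m-1}|\cos(\delta-\phi)|
+|\cos\phi|^m|\sin(\delta-\phi)|\Big)\,d\phi.\]
As $m\to\infty$ this tends to $\cos\delta\leq\sqrt3/2$, uniformly in $\delta$.
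Fix $m$ so large that it is at most $0.9$ and that
$\pi\sum_{k>m}(\sqrt3/2)^k\leq0.05$. By continuity there is
$\epsilon\in(0,\pi/6)$ with the following property: if the first $m$ angles lie
within $\epsilon$ of a point, and the next is at distance at least $\pi/6$ from
that point, then $I_{m+1}\leq0.95$.

If $n$ is large enough, some $m$ of the angles lie within $\epsilon$ of one
point. Since we are not in case (a), another angle is at distance at least
$\pi/6$ from that point. List these $m+1$ angles first. Then
\eqref{eq:increment} gives $I_n\leq0.95+0.05=1$.
\end{proof}

\begin{thm}\label{thm:exact}
For all sufficiently large $n$, we have $\hvol(L_{1,n-1})=2\sigma_n$.
\end{thm}
\begin{proof}
The upper bound is Proposition \ref{prp:split} with $k=l=0$. For the lower
bound, let the line $E$ be spanned by a unit vector $u$. Then
\[D=\Big|\sum_ju_j^2s_j\prod_{i\neq j}c_i\Big|.\]
Since $\EE u_j^2=1/n$, the triangle inequality and Lemma \ref{lma:arcs} give
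\[F(\theta)\leq\frac{2I_n(\theta)}{n}\leq\frac2n=F(0).\]
The result follows from Corollary \ref{cor:lower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{EL} J.~D. Evans and Y.~Lekili.
Floer cohomology of the Chiang Lagrangian.
{\em Selecta Math. (N.S.)}, 21:1361--1404, 2015.

\bibitem{Howard} R.~Howard.
The kinematic formula in Riemannian homogeneous spaces.
{\em Mem. Amer. Math. Soc.}, 106(509), 1993.

\bibitem{IO} H.~Iriyeh and H.~Ono.
Almost all Lagrangian torus orbits in $\cp{n}$ are not Hamiltonian volume
minimizing.
{\em Ann. Global Anal. Geom.}, 50:85--96, 2016.

\bibitem{IOS} H.~Iriyeh, H.~Ono, and T.~Sakai.
Integral geometry and Hamiltonian volume minimizing property of a totally
geodesic Lagrangian torus in $S^2\times S^2$.
{\em Proc. Japan Acad. Ser. A Math. Sci.}, 79:167--170, 2003.

\bibitem{IST} H.~Iriyeh, T.~Sakai, and H.~Tasaki.
Lagrangian Floer homology of a pair of real forms in Hermitian symmetric spaces
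of compact type.
{\em J. Math. Soc. Japan}, 65:1135--1151, 2013.

\bibitem{Le} H.~V. L\^e.
Application of integral geometry to minimal surfaces.
{\em Internat. J. Math.}, 4:89--111, 1993.

\bibitem{MO} H.~Ma and Y.~Ohnita.
On Lagrangian submanifolds in complex hyperquadrics and isoparametric
hypersurfaces in spheres.
{\em Math. Z.}, 261:749--785, 2009.

\bibitem{MW} C.~Y. Mak and W.~Wu.
Dehn twist exact sequences through Lagrangian cobordism.
{\em Compos. Math.}, 154:2485--2533, 2018.

\bibitem{Oh90} Y.-G. Oh.
Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler
manifolds.
{\em Invent. Math.}, 101:501--519, 1990.

\bibitem{Oh93} Y.-G. Oh.
Volume minimization of Lagrangian submanifolds under Hamiltonian deformations.
{\em Math. Z.}, 212:175--192, 1993.

\bibitem{Oh95} Y.-G. Oh.
Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks, III:
Arnold--Givental conjecture.
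In {\em The Floer memorial volume}, Progr. Math. 133, pages 555--573.
Birkh\"auser, 1995.

\bibitem{Pol} L.~Polterovich.
{\em The geometry of the group of symplectic diffeomorphisms}.
Birkh\"auser, 2001.

\bibitem{Vit} C.~Viterbo.
Metric and isoperimetric problems in symplectic geometry.
{\em J. Amer. Math. Soc.}, 13:411--431, 2000.

\end{thebibliography}

\end{document}
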